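\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcV}{\mathcal V}
\newcommand{\mcW}{\mathcal W}
\newcommand{\mcY}{\mathcal Y}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{exmple}{Example}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\proof}{\noindent{\textsl{Proof}.}\hskip 3pt}
\newcommand{\proofend}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\bf\Large Finite real curves of given genus,\\
double covers of contact curves,\\
and\\
sharp bounds on real surfaces\par}
\end{center}
\begin{center}
Claude\\
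Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent{\large\bf Introduction}

\bigskip

A real variety means a variety $X$ defined over $\RR$, and $\RR X$ denotes its set of real points. Irreducibility and singularities always refer to the complexification. If $L$ is a real line bundle, a real section of $2L$ has a well defined sign at each real point.

\begin{defin}{\rm
Let $X$ be a smooth irreducible real projective surface with $\RR X\neq\emptyset$, and let $L$ be an ample real line bundle. A \emph{finite curve of class $2L$} is a reduced curve $C$ cut out by a real section of $2L$ which is nonnegative on $\RR X$. Its \emph{genus} $g$ is defined by requiring that the normalization of $C$ have Euler characteristic $2-2g$. We denote by $\delta_g(X,L)$ the largest number of real points of a finite curve of class $2L$ and genus $g$.}
\end{defin}

Every real point of such a curve is singular, so $\RR C$ is indeed finite. Conversely, if $\RR X$ is connected, every reduced real curve in $|2L|$ with finitely many real points is of this kind. Let $p_a(2L)$ be the arithmetic genus of the class. Two upper bounds are known:
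\begin{equation}\label{eq:upper}
\delta_g(X,L)\le\min\{\,L^2+g+c(X),\ p_a(2L)-g\,\},
\end{equation}
where
\[
c(X)=h^{1,1}(X)-b_1(X)+\chi(\RR X)-1 .
\]
The second is the genus formula. The first is a refinement of the inequality of Petrovsky \cite{petrovsky}, due to Brugall\'e, Degtyarev, Itenberg and Mangolte \cite[Theorems 2.5 and 2.8]{bdim}.

For the plane we write $\delta_g(k)=\delta_g(\PP^2,\mcO(k))$. Problem 1.1 of \cite{bdim} asks for the value of $\delta_g(k)$ for all $k\ge1$ and $g\ge0$, and for the maximum $\delta(k)$ over all genera. The latter question goes back to Hilbert \cite{hilbert} and to Choi, Lam and Reznick \cite{clr}, who obtained $\delta(k)\gtrsim\frac{10}9k^2$. It is shown in \cite{bdim} that $\delta_g(k)=k^2+g+1$ for $g\le k-3$, and that every projective toric surface carries finite curves of class $2kL$ with asymptotically $\frac43k^2L^2$ real points, whereas (\ref{eq:upper}) allows $\frac32k^2L^2$. On ruled surfaces and on the sphere, that paper obtains sharp results for small degree or small genus.

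We solve the problem in every genus, on the plane and on the other minimal surfaces which are rational over $\RR$. Let $\Sigma_n$ $(n\ge0)$ be the Hirzebruch surface with its standard real structure, and let $Q\subset\PP^3$ be the quadric with $\RR Q=S^2$. One has $c(\PP^2)=c(\Sigma_n)=1$ and $c(Q)=3$.

\begin{thm}\label{thm:exact}
Let $X$ be $\PP^2$, $\Sigma_n$ or $Q$. For every ample real line bundle $L$ and every $g$ with $0\le g\le p_a(2L)$, equality holds in {\rm(\ref{eq:upper})}, and it is attained by an irreducible nodal curve. In particular,
\begin{eqnarray*}
\delta_g(k)&=&\min\{\,k^2+g+1,\ (k-1)(2k-1)-g\,\},\\
\delta_g(Q,\mcO(k))&=&\min\{\,2k^2+g+3,\ (2k-1)^2-g\,\}.
\end{eqnarray*}
\end{thm}

If the genus is left free, our curves give $\delta(k)=\frac32k(k-1)+1$, and the corresponding maximum on the sphere is $3k^2-2k+2$ for $k\ge2$ (Corollary~\ref{cor:free}). On an arbitrary surface, we determine the leading term.

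\begin{thm}\label{thm:asymp}
Let $X$ be any smooth irreducible real projective surface with $\RR X\ne\emptyset$, and let $L$ be an ample real line bundle. Let $g_k\le p_a(2kL)$ be integers such that $g_k/(k^2L^2)$ tends to $\gamma\in(0,2]$. Then
\[
\lim_{k\to\infty}\frac{\delta_{g_k}(X,kL)}{k^2L^2}=\min\{1+\gamma,\ 2-\gamma\}.
\]
\end{thm}

The construction has two steps.

\begin{enumerate}
\item[(I)] We take a rational curve with many tangencies to the branch locus of a double cover, and we pull it back. A tangency gives one real point. A node gives either two real points or a pair of imaginary nodes, according to its position.
\item[(II)] The resulting curves have long Newton triangles of small width. We glue them along a zigzag whose vertices all lie on the boundary of the total polygon, and no real point is lost.
\end{enumerate}

Pulling back a bigonal curve whose oval touches a branch curve is an idea from \cite[\S3]{bdim}. Long triangles of bounded width were used by Brugall\'e \cite{brugalle} for smooth curves. The gluing is the patchworking of Viro \cite{viro}, as extended to nodal curves by Shustin \cite{shustin}. The new ingredients are the curves of Proposition~\ref{prop:thin}, which are extremal for each number of imaginary nodes, and a non-toric piece which accounts for the larger constant on the sphere.

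\begin{rem}{\rm
The sphere also carries curves of odd bidegree with finitely many real points. Their class is not of the form $2L$, and we do not treat them.}
\end{rem}

In \S1 and \S2 we collect what we need on deformations of nodes and on toric surfaces. Step (I) is carried out in \S3, and step (II) in \S4. The two theorems are proved in \S5, which closes with explicit examples.

\section{Nodes of nonnegative sections}

The two lemmas of this section are forms of the classical argument of Severi and Brusotti, in which we keep track of the sign.

Let $\pi:\mcY\to\AAA^1$ be a projective real morphism with fibers $Y_t$. Let $\mcL$ be a real line bundle on $\mcY$, and let $\mcW$ be a finite dimensional space of real sections of $2\mcL$. A single surface is regarded as a constant family.

\begin{defin}{\rm
Let $t\in\RR$ and $f\in\mcW$. Let $Z\subset Y_t$ be a finite set, invariant under conjugation, at whose points $\pi$ is smooth of relative dimension $2$. We call $(f,Z)$ \emph{regular} on $Y_t$ if
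\begin{enumerate}
\item[(R1)] the curve $f=0$ in $Y_t$ has a node at each point of $Z$,
\item[(R2)] $f>0$ on $\RR Y_t\setminus Z$, and
\item[(R3)] the evaluation map from $\mcW\otimes\CC$ to the sum of the fibers of $2\mcL$ at the points of $Z$ is surjective.
\end{enumerate}
It has \emph{type} $(r,s)$ if $Z$ consists of $r$ real points and $s$ imaginary pairs.}
\end{defin}

\begin{lem}\label{lem:persist}
Let $(f,Z)$ be regular on $Y_0$, and let $Z'\subset Z$ be invariant under conjugation. For all small $t>0$ there is a regular pair $(f_t,Z_t)$ on $Y_t$ with the following properties:
\begin{enumerate}
\item[(i)] $f_t\to f$ as $t\to0$, and $Z_t$ consists of one point tending to each point of $Z'$;
\item[(ii)] in a fixed neighborhood of $Z$, the curve $f_t=0$ in $Y_t$ is smooth outside $Z_t$.
\end{enumerate}
\end{lem}

\proof
Near the points of $Z$, choose fiber coordinates and trivializations of $\mcL$ compatible with conjugation. For $(t,f')$ near $(0,f)$, the function $f'|_{Y_t}$ has a unique critical point near $z\in Z$, and it is nondegenerate. Let $c_z(t,f')$ be the critical value. Its derivative with respect to $f'$ at $(0,f)$ is evaluation at $z$. By (R3), the map $f'\mapsto(c_z(0,f'))_{z}$ is a submersion at $f$ from $\mcW$ to the real vector space $\{c_{\bar z}=\overline{c_z}\}$. Hence we can find $f_t\to f$ with $c_z(t,f_t)=0$ for $z\in Z'$ and $c_z(t,f_t)=t$ for $z\in Z\setminus Z'$. This gives (i), (ii) and (R1), and (R3) is an open condition.

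At a real point $z\in Z$ the Hessian of $f$ is positive definite, by (R1) and (R2). So $f_t$ is strictly convex on a fixed small real ball around $z$, with minimum $c_z\ge0$. Outside these balls, $f_t>0$ on $\RR Y_t$ by (R2) and the properness of $\pi$.
\proofend

\begin{lem}\label{lem:bertini}
Let $M$ and $N$ be very ample real line bundles on a smooth surface $X$. Suppose that there is a regular pair $(f,Z)$ of type $(r,s)$, with $\mcW$ the space of all real sections of $2M$. Then there is a finite curve of class $2(M+N)$ whose singular points are exactly $r$ real nodes and $s$ pairs of imaginary nodes.
\end{lem}

\proof
Multiply $f$ by the sum of the squares of a general real basis of $H^0(N)$. This gives a regular pair $(f_0,Z)$ for $2(M+N)$. The equations $c_z=0$ define a germ of a complex manifold $\mcV\subset H^0(2M+2N)$ at $f_0$, invariant under conjugation. A member $f'$ of $\mcV$ has a set of nodes $Z(f')$ near $Z$, which imposes independent conditions on $H^0(2M)$. The tangent space $T_{f'}\mcV$ consists of the sections vanishing on $Z(f')$.

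Let $x\notin Z(f')$. For each $z\in Z(f')$, take a section of $2M$ which is nonzero at $z$ and vanishes on the rest of $Z(f')$, and multiply it by a section of $N$ which vanishes at $x$ but not at $z$. Using these products as corrections, we obtain a section of $2M+N$ vanishing on $Z(f')$ but not at $x$. Since $N$ is very ample, it follows that $T_{f'}\mcV$ generates the $1$-jets at $x$.

Therefore the pairs $(f',x)$ such that $x\notin Z(f')$ is a singular point of $f'=0$ form a complex manifold of dimension $\dim\mcV-1$, or the empty set. Its image in $\mcV$ lies in a countable union of complex submanifolds of positive codimension, and so meets the real part of $\mcV$ in a set of measure zero. A real $f'$ near $f_0$ outside this set is nonnegative, as in Lemma~\ref{lem:persist}, and defines the required curve.
\proofend

\section{Toric surfaces}

\subsection{Admissible polynomials}

For a convex lattice polygon $\Delta$, let $V(\Delta)$ be twice its area and $I(\Delta)$ the number of its interior lattice points. Let $Y$ be a projective toric surface whose fan refines the normal fan of $\Delta$, with the standard real structure, and let $L$ be the line bundle given by $\Delta$. By Pick's formula,
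\begin{equation}\label{eq:pick}
L^2=V(\Delta),\qquad p_a(2L)=V(\Delta)+2I(\Delta)-1 .
\end{equation}

\begin{defin}{\rm
A real Laurent polynomial $f$ with Newton polygon $2\Delta$ is \emph{admissible for $\Delta$} if
\begin{enumerate}
\item[(A1)] $f\ge0$ on $(\RR^*)^2$,
\item[(A2)] the truncation of $f$ to each edge, viewed as a polynomial in one variable, has only simple non-real roots,
\item[(A3)] the curve $f=0$ in $(\CC^*)^2$ has only nodes as singularities, and
\item[(A4)] this curve is irreducible, or is the union of two conjugate irreducible curves.
\end{enumerate}
It has type $(r,s)$ if its set of nodes $Z$ consists of $r$ real points and $s$ imaginary pairs.}
\end{defin}

By (A2), the curve $C\subset Y$ defined by $f$ avoids the fixed points of the torus, and meets the toric boundary transversely at imaginary points. Hence $f>0$ on $\RR Y\setminus Z$.

\begin{lem}\label{lem:indep}
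Let $f$ be admissible for $\Delta$, and let $e$ be an edge of $\Delta$. Then $Z$ imposes independent conditions on the polynomials supported in $2\Delta\setminus2e$. In particular, $(f,Z)$ is regular on $Y$.
\end{lem}

\proof
We may take $Y$ smooth. Let $D\sim-K_Y$ be the boundary, and let $D_e$ be the component corresponding to $e$. The polynomials in question are the sections of $\mcO_Y(C-D_e)$. They surject onto $H^0(\mcO_C(C-D_e))$, because $H^1(\mcO_Y(-D_e))=0$. Let $\nu:\widetilde C\to C$ be the normalization. By adjunction, the subsheaf of $\mcO_C(C-D_e)$ of sections vanishing on $Z$ is
\[
\nu_*\mcO_{\widetilde C}\bigl(K_{\widetilde C}+\nu^*(D-D_e)\bigr).
\]
Every component of $C$ meets $D-D_e$, for otherwise all monomials without a pole along $D_e$ would be constant on it. So this sheaf has no $H^1$, and the lemma follows.
\proofend

\subsection{Gluing along a primitive edge}

Let $e$ be an edge of $\Delta$ of lattice length one, and let $p$ and $q$ be the monomials at its ends. The truncation of an admissible $f$ to $2e$ has the form
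\[
ap^2+2\kappa\sqrt{ab}\,pq+bq^2,\qquad a,b>0,\quad -1<\kappa<1 .
\]
We call $\kappa$ the \emph{invariant} of $f$ on $e$. Affine automorphisms of the lattice, positive rescalings of the variables and multiplication by positive constants preserve admissibility, type and invariants. The last two operations change $(a,b)$ arbitrarily.

The next statement is a simple case of patchworking \cite{viro,shustin}. We include the argument because it is used again in \S4.

\begin{prop}\label{prop:glue}
Let $\Delta$ be cut into convex lattice polygons $\Delta'$ and $\Delta''$ by a segment $e$ of lattice length one. Let $f'$ and $f''$ be admissible for $\Delta'$ and $\Delta''$, of types $(r',s')$ and $(r'',s'')$, with the same invariant on $e$. Then there is an admissible $f$ for $\Delta$ of type $(r'+r'',s'+s'')$. It is irreducible if $f'$ or $f''$ is. On any primitive edge common to $\Delta$ and $\Delta''$, its invariant can be taken arbitrarily close to that of $f''$.
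\end{prop}

\proof
We may assume that $e$ lies on the horizontal axis, that $\Delta'$ lies above it, and that the two truncations to $2e$ coincide. Put $\lambda(i,j)=\max\{0,-j\}$. The polyhedron $\{(v,h)\mid v\in\Delta,\ h\ge\lambda(v)\}$ defines a toric family $\mcY\to\AAA^1$ and a line bundle $\mcL$. For $t\neq0$ the fiber is the toric surface of $\Delta$, while $Y_0$ is the union of the toric surfaces of $\Delta'$ and $\Delta''$.

Let $\mcW$ be spanned by the sections $t^{\lambda(i,j)}x^iy^j$ with $(i,j)\in2\Delta$. The coefficients of $f'$ and $f''$ define an element of $\mcW$. Together with the nodes of $f'$ and $f''$, it is a regular pair on $Y_0$ by Lemma~\ref{lem:indep}. Apply Lemma~\ref{lem:persist}, keeping all nodes, and let $C_t\subset Y_t$ be the resulting curves.

The curve $C_0$ meets the double curve of $Y_0$ at two conjugate points. There $\mcY$ has coordinates $(x,y,z)$ with $t=yz$. By (A2) the equation of $C_t$ can be solved for $x$, so $C_t$ is locally the annulus $yz=t$. At all other points of $C_0$, apart from the chosen nodes, the family and the curve are smooth, and the curve is transverse to the boundary. Thus (A1), (A2) and (A3) hold for small $t>0$, and the type is as stated.

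Finally, the smooth part of $C_t$ is obtained by joining the smooth parts of the two halves of $C_0$ by the two annuli. If a half has two conjugate components, each contains one of the two crossing points. This proves (A4) and the assertion on irreducibility. The assertion on invariants follows from the convergence in $\mcW$.
\proofend

\section{Double covers of contact curves}

For $m\ge1$, let $\Theta_m$ be the triangle with vertices $(0,1)$, $(0,-1)$ and $(m,0)$. Then $V(\Theta_m)=2m$ and $I(\Theta_m)=m-1$, and the two edges through $(m,0)$ are primitive. The following is the main construction.

\begin{prop}\label{prop:thin}
Let $0\le s\le m-1$. There is $\eta>0$ such that, for every $\kappa\in(-1,-1+\eta)$, there is an admissible polynomial for $\Theta_m$ of type $(3m-1-s,\,s)$ with invariant $\kappa$ on both primitive edges. It is irreducible if $s<m-1$.
\end{prop}

We first perturb $\cos m\theta$ in such a way that prescribed extrema keep the values $\pm1$. Let $T_m$ be the Chebyshev polynomial, so that $T_m(\cos\theta)=\cos m\theta$, and put $x_j=\cos(j\pi/m)$. Fix a subset $J\subset\{1,\dots,m-1\}$ with $s$ elements, and a monic polynomial $R$ of degree $m-1-s$ with simple roots in $(1,\infty)$. For a real polynomial $B$ of degree $m$, a real vector $c=(c_j)_{j\in J}$ and $\varepsilon\in\RR$, put
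\[
P(x)=R(x)\prod_{j\in J}(x-c_j),\qquad w(\theta)=\sin\theta\,P(\cos\theta),
\]
\[
h(\theta)=B(\cos\theta)+\varepsilon w(\theta).
\]
We work near the point $o$ given by $B=T_m$, $c_j=x_j$, $\varepsilon=0$. There the zeros of $w$ are simple. The trigonometric polynomial $h$ has degree $m$, and it has one nondegenerate real critical point $\theta_i$ near $i\pi/m$ for each $i\in\ZZ/2m\ZZ$. These are all of its critical points in $\CC/2\pi\ZZ$.

\begin{lem}\label{lem:trig}
For small $\varepsilon>0$ one can choose $B$ and $c$, depending continuously on $\varepsilon$ and tending to $T_m$ and $(x_j)$, so that $|h|\le1$ on $\RR$ and $|h(\theta_i)|=1$ for exactly $m+1+s$ indices $i$.
\end{lem}

\proof
The functions $v_i=(-1)^ih(\theta_i)$ are analytic in $(B,c,\varepsilon)$ and equal to $1$ at $o$. As $w$ is odd, $v_{-i}(B,c,\varepsilon)=v_i(B,c,-\varepsilon)$. Hence, for $1\le j\le m-1$, the function
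\[
u_j=\frac{v_j-v_{-j}}{2\varepsilon}
\]
is analytic as well, and $u_j(T_m,c,0)=(-1)^jw(j\pi/m)$. So $u_j(o)=0$ exactly when $j\in J$. For $1\le j\le m-1$ with $j\notin J$, let $i(j)$ be $j$ if $u_j(o)>0$, and $-j$ otherwise. For $j\in J\cup\{0,m\}$, let $i(j)=j$. Consider the equations
\begin{equation}\label{eq:system}
v_{i(j)}=1\quad(0\le j\le m),\qquad u_j=0\quad(j\in J).
\end{equation}
At $o$, the derivative of $v_{i(j)}$ in a direction $\dot B$ is $(-1)^j\dot B(x_j)$, and its derivative with respect to $c$ is zero. The map $\dot B\mapsto(\dot B(x_j))_{0\le j\le m}$ is invertible. The matrix $(\partial u_j/\partial c_l)_{j,l\in J}$ at $o$ is diagonal with nonzero entries. By the implicit function theorem, (\ref{eq:system}) determines $B$ and $c$ as functions of $\varepsilon$.

For small $\varepsilon>0$ we then have $v_0=v_m=1$, and $v_j=v_{-j}=1$ for $j\in J$. For the remaining $j$, one of $v_{\pm j}$ equals $1$ and the other lies in $(0,1)$. This proves the lemma.
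\proofend

\noindent{\sl Proof of Proposition~\ref{prop:thin}.}
Take $h$ as in Lemma~\ref{lem:trig}, and let $\Gamma$ be the curve in the $(x,\sigma)$-plane defined by
\[
\Phi(x,\sigma)=(\sigma-B(x))^2-\varepsilon^2(1-x^2)P(x)^2 .
\]
Its singular points are $m-1$ nodes $(\xi,B(\xi))$, where $P(\xi)=0$. Since
\begin{equation}\label{eq:split}
\Phi(\cos\theta,\sigma)=(\sigma-h(\theta))(\sigma-h(-\theta)),
\end{equation}
its normalization is given by $\theta\mapsto(\cos\theta,h(\theta))$, $\theta\in\CC/2\pi\ZZ$. We pull $\Gamma$ back by the double cover $\sigma=\frac12(y+y^{-1})$, which is branched along the lines $\sigma=\pm1$. That is, we put
\[
f(x,y)=\Phi\left(x,\frac{y+y^{-1}}2\right).
\]
For real $y$ we have $|\sigma|\ge1$. So $f\ge0$ for $|x|\le1$ by (\ref{eq:split}), and $f\ge0$ for $|x|\ge1$ by the definition of $\Phi$.

We locate the nodes of $\Gamma$. If $\xi$ is a root of $R$, then $T_m(\xi)>1$, so $B(\xi)>1$ and the node lifts to two real nodes. Let $\xi=c_j=\cos\theta$ with $\theta$ real, so that $B(\xi)=h(\theta)=h(-\theta)$. If this value were $\pm1$, both $\theta$ and $-\theta$ would be extrema of $h$. Then $2\varepsilon w'(\theta)=h'(\theta)+h'(-\theta)=0$, although $\theta$ is a simple zero of $w$. Hence $|B(\xi)|<1$, and the node lifts to a pair of imaginary nodes.

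In particular, $\Gamma$ meets the branch lines only at smooth points. By Lemma~\ref{lem:trig}, it is simply tangent to them at $m+1+s$ real points and is transverse elsewhere. Each tangency lifts to a real node. Thus the curve $f=0$ in $\CC\times\CC^*$ is nodal, with $s$ imaginary pairs and
\[
2(m-1-s)+(m+1+s)=3m-1-s
\]
real nodes.

The equations $h=\pm1$ have $4m$ solutions counted with multiplicity. So the induced double cover of the complete normalization $\PP^1$ of $\Gamma$ has $4m-2(m+1+s)=2(m-1-s)$ branch points. If $s<m-1$, it is irreducible. If $s=m-1$, it has two components. These are conjugate, since a real component would be isomorphic to this $\PP^1$ over $\RR$ and would have infinitely many real points.

Replace $x$ by $x+\xi_0$, where $\xi_0>1$ and $P(\xi_0)\neq0$. Now all nodes lie in $(\CC^*)^2$. The polynomial $f(0,y)$ has four simple non-real roots, because $\Phi(\xi_0,\sigma)$ has two non-real roots. The Newton polygon of $f$ is $2\Theta_m$, and its other two edge truncations are
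\[
\left(\tfrac12y^{\pm1}-bx^m\right)^2+\varepsilon^2x^{2m},
\]
where $b>0$ is the leading coefficient of $B$. So $f$ is admissible. Its invariant $-b/\sqrt{b^2+\varepsilon^2}$ is continuous in $\varepsilon$, exceeds $-1$, and tends to $-1$ as $\varepsilon\to0$. It therefore takes all values in some interval $(-1,-1+\eta)$.
\proofend

Triangles of width one are easier.

\begin{lem}\label{lem:flat}
Let $m\ge1$ and $|\kappa|<1$. The triangle with vertices $(0,0)$, $(m,0)$ and $(0,1)$ has an admissible polynomial of type $(m,0)$ with invariant $\kappa$ on the edge from $(m,0)$ to $(0,1)$.
\end{lem}

\proof
Let $R(x)$ be monic with $m$ simple nonzero real roots, and take
\[
f=(y-1)^2+2\kappa(y-1)R+R^2=(y-1-\mu R)(y-1-\bar\mu R),
\]
where $\mu\notin\RR$. The two smooth components meet transversely at $m$ real points. The roots of $f(x,0)$ are simple because all critical values of $R$ are real. The remaining conditions are clear.
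\proofend

\section{Applications to minimal rational surfaces}

Let $a\ge1$ and $n,b\ge0$ be integers with $n+b>0$, and put $\ell_j=b+n(a-j)$. Let $\Delta(n,a,b)$ be the polygon with vertices $(0,0)$, $(\ell_0,0)$, $(\ell_a,a)$ and $(0,a)$. The polygon of $(\PP^2,\mcO(k))$ is $\Delta(1,k,0)$, and the ample classes on $\Sigma_n$ have the polygons $\Delta(n,a,b)$ with $b\ge1$.

For $0\le j\le a$, put $A_j=(0,j)$ if $j$ is even and $A_j=(\ell_j,j)$ if $j$ is odd. The segments $A_jA_{j+1}$ are primitive. They cut the polygon into the following triangles:
\begin{itemize}
\item $\Delta_0$, spanned by the bottom edge and $A_1$;
\item $\Delta_j$, with vertices $A_{j-1}$, $A_j$ and $A_{j+1}$, for $1\le j\le a-1$;
\item $\Delta_a$, spanned by the top edge and $A_{a-1}$, which is omitted if $b=0$.
\end{itemize}
For $1\le j\le a-1$, the midpoint of $A_{j-1}A_{j+1}$ is a lattice point at horizontal distance $\ell_j$ from $A_j$. So $\Delta_j$ is lattice equivalent to $\Theta_{\ell_j}$. The triangles $\Delta_0$ and $\Delta_a$ are equivalent to those of Lemma~\ref{lem:flat}, with the cutting segment as the distinguished edge.

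\begin{thm}\label{thm:trapezoid}
Let $\Delta=\Delta_0\cup\dots\cup\Delta_j$ for some $j$; in particular, $\Delta$ may be $\Delta(n,a,b)$. For every $s$ with $0\le s\le I(\Delta)$, there is an admissible polynomial for $\Delta$ of type
\[
\bigl(V(\Delta)+I(\Delta)-s,\ s\bigr),
\]
which is irreducible if $s<I(\Delta)$. If $j<a$, its invariant on $A_jA_{j+1}$ can be taken arbitrarily close to $-1$.
\end{thm}

\proof
The partial unions are convex. Both $V$ and $I$ are additive, since the cutting segments are primitive and end on the boundary. Write $s=\sum s_i$ with $0\le s_i\le I(\Delta_i)$. By Proposition~\ref{prop:thin} and Lemma~\ref{lem:flat}, for every small $\eta>0$, each $\Delta_i$ has an admissible polynomial of type $(V(\Delta_i)+I(\Delta_i)-s_i,\,s_i)$ whose invariant on the cutting segments is any prescribed number in $(-1,-1+\eta)$. It is irreducible if $s_i<I(\Delta_i)$.

We attach the triangles one at a time by Proposition~\ref{prop:glue}. After each step, we can keep the invariant on the next segment in the open interval $(-1,-1+\eta)$, and we choose the next polynomial with that invariant.
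\proofend

For the sphere and $L=\mcO(k)$, we have $L^2=2k^2$ and $p_a(2L)=(2k-1)^2$, as for the quadratic cone with polygon $\Delta(2,k,0)$. We gain a real point by replacing the piece $\Theta_2$ at the vertex of the cone with a piece on the affine quadric
\[
A:\ UW=V^2+1 .
\]
Give $U$, $V$ and $W$ the weights $2$, $3$ and $4$. We write functions on $A$ in the basis of monomials $V^iU^j$ and $V^iW^j$.

\begin{lem}\label{lem:cap}
For every $\kappa>-1$ close enough to $-1$, there is a real function $f'$ on $A$ with the following properties:
\begin{enumerate}
\item[(i)] $f'=W^2+2\kappa UV^2+U^4+(\mbox{terms of weight at most }7)$, and $f'\ge0$ on $\RR A$;
\item[(ii)] the curve $f'=0$ consists of two conjugate smooth irreducible curves, which meet transversely at exactly six points, all real;
\item[(iii)] these points impose independent conditions on the functions of weight at most $7$.
\end{enumerate}
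\end{lem}

\proof
Let $\alpha$ be a complex number with $|\alpha|=1$ and $\mathop{\rm Re}\alpha=-\kappa$. Write $\mathrm i=\sqrt{-1}$ and put
\[
G=\left(V-\mathrm i+\frac{\mathrm i}4U\right)^2+3U^2-\alpha U^3,\qquad f'=\frac{G\overline G}{U^2},
\]
where $\overline G$ has the conjugate coefficients. Expanding with $(V-\mathrm i)(V+\mathrm i)=UW$ gives (i).

Put $\tau=(V-\mathrm i)/U=W/(V+\mathrm i)$. Then $G/U^2=(\tau+\mathrm i/4)^2+3-\alpha U$. Hence the curve $f'=0$ is the union of the smooth curve $C^+$ parametrized by
\[
\alpha U=\left(\tau+\frac{\mathrm i}4\right)^2+3,\qquad V=\mathrm i+\tau U,\qquad W=\tau(V+\mathrm i)\qquad(\tau\in\CC)
\]
and its conjugate $C^-$. Their intersection is given by $\overline G|_{C^+}=0$. This is a nonzero polynomial in $\tau$, as it equals $-4$ where $U=0$. Its degree is $6$ if $\alpha\notin\RR$, and at most $5$ if $\alpha=1$.

For $\alpha=1$, the curve $C^+$ has five real points. Two are given by $\tau=\pm1-\mathrm i/4$, where $(U,V)=(4,\pm4)$. The other three are given by $\tau=\mathrm iq$ and $V=0$, where $q$ is a root of
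\[
q\left(3-(q+\tfrac14)^2\right)+1 .
\]
This cubic has three real roots, since its signs at $-\infty$, $-1$, $0$ and $\infty$ alternate. So $\overline G|_{C^+}$ has exactly five roots, all simple. For non-real $\alpha$ near $1$, there are five transverse intersection points near these, and a sixth with $\tau$ large. Conjugation permutes the six points and fixes the first five, so it fixes all of them. This proves (ii).

On $C^+$ the functions $1$, $U$, $V$, $U^2$ and $UV$ have degrees $0$, $2$, $3$, $4$ and $5$ in $\tau$. Moreover,
\[
W=\alpha U^2-\frac{47}{16}U-\frac{\mathrm i}2(V-\mathrm i)+2\mathrm i\tau .
\]
Thus all polynomials of degree at most $5$ in $\tau$ are restrictions of functions of weight at most $5$. This proves (iii).
\proofend

\begin{thm}\label{thm:sphere}
Let $k\ge2$ and $0\le s\le k(k-2)$. Then $Q$ carries a regular pair of type $(3k^2-2k+2-s,\,s)$ in the class $\mcO(2k)$, whose curve has no other singular points. The curve is irreducible if $s<k(k-2)$, and has two conjugate components if $s=k(k-2)$.
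\end{thm}

\proof
Consider the family of quadrics in $\PP^3$ with affine equation $uw=v^2+t^6$. For real $t\ne0$ the fiber is isomorphic to $Q$ over $\RR$. For $t=0$ it is the toric surface of $\Delta(2,k,0)$. After exchanging $u$ and $w$ if necessary, the vertices $A_k$, $A_{k-1}$ and $A_{k-2}$ correspond to the monomials $1$, $w$ and $u^2$. Put $\Delta''=\Delta_0\cup\dots\cup\Delta_{k-2}$, so that
\[
V(\Delta'')=2k^2-4,\qquad I(\Delta'')=k(k-2).
\]

Let $\mcY$ be the weighted blow-up of the total space at the origin, with weights $(2,3,4,1)$ for $(u,v,w,t)$. Then $Y_0=Y'\cup Y''$, where
\[
Y'=\{UW=V^2+S^6\}\subset\PP(2,3,4,1)
\]
is the exceptional divisor and $Y''$ is the strict transform of the cone. The two components meet along $S=0$. Where $S\ne0$, the coordinates $(u/t^2,v/t^3,w/t^4,t)$ identify $\mcY$ with $A\times\AAA^1$. The sheaf $\mcO(-4Y')$ is invertible, being generated at each point of $Y'$ by one of $u^2$, $w$ and $t^4$. Put $\mcL=\mcO(k)\otimes\mcO(-4Y')$. On the toric surface $Y''$ it has the polygon $\Delta''$.

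Let $\mcW$ be spanned by the sections $t^{\max\{0,\,8-\omega\}}\mu$ of $2\mcL$, where $\mu$ runs over the monomials $v^iu^j$ and $v^iw^j$ of degree at most $2k$, and $\omega$ is the weight of $\mu$. Restriction to $Y'$ keeps the terms with $\omega\le8$, and restriction to $Y''$ keeps those with $\omega\ge8$.

By Theorem~\ref{thm:trapezoid}, there is an admissible $f''$ for $\Delta''$ of type $(3k^2-2k-4-s,\,s)$ whose invariant $\kappa$ on $A_{k-2}A_{k-1}$ is close to $-1$. We rescale it so that its part of weight $8$ is $w^2+2\kappa uv^2+u^4$. Together with $f'$ from Lemma~\ref{lem:cap}, it defines an element of $\mcW$. With the nodes of $f'$ and $f''$, this is a regular pair on $Y_0$ by Lemmas~\ref{lem:indep} and~\ref{lem:cap}. We apply Lemma~\ref{lem:persist}, keeping all nodes.

The limit curve crosses $Y'\cap Y''$ at two conjugate points, where $UVW\neq0$. Near them $\mcY$ has local coordinates $(\rho,S,V)$, given by
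\[
u=\rho^2,\qquad v=\rho^3V,\qquad w=\rho^4(V^2+S^6),\qquad t=\rho S .
\]
On $\rho=S=0$ the equation of the limit curve is $V^4+2\kappa V^2+1=0$, which has simple roots. So the deformed curve is again locally the annulus $\rho S=t$. The assertions on singular points and components now follow as in Proposition~\ref{prop:glue}. For $s=k(k-2)$ the curve has $(2k-1)^2+1$ nodes, so it cannot be irreducible.
\proofend

\section{Proofs of Theorems~\ref{thm:exact} and~\ref{thm:asymp}}

\noindent{\sl Proof of Theorem~\ref{thm:exact}.}
By (\ref{eq:upper}), it suffices to construct the curves. Write $p_a=p_a(2L)$, and let $g_0$ be the genus at which the two bounds agree, so that $L^2+g_0+c(X)=p_a-g_0$.

If $X$ is $\PP^2$ or $\Sigma_n$ and $\Delta$ is the polygon of $L$, then $g_0=I(\Delta)-1$ by (\ref{eq:pick}). If $X=Q$, then $L=\mcO(k)$ for some $k$, and $g_0=k(k-2)-1$; assume for the moment that $k\ge2$. In both cases, Theorems~\ref{thm:trapezoid} and~\ref{thm:sphere} provide, for $0\le s\le g_0+1$, a nodal finite curve with $p_a-g_0-s$ real nodes and $s$ imaginary pairs. Its genus is
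\[
p_a-(p_a-g_0-s)-2s=g_0-s,
\]
and it is irreducible if $s\le g_0$. For $0\le g\le g_0$ we take $s=g_0-g$, and obtain $L^2+g+c(X)$ real points.

For $g_0<g\le p_a$ we start from the curve with $s=0$, and remove $g-g_0$ of its nodes by Lemma~\ref{lem:persist}. The new curve is finite, has genus $g$, and has $p_a-g$ real points. It is irreducible. Indeed, the original curve is either irreducible, or the union of two conjugate components which both pass through every real node.

There remains $X=Q$ with $k=1$. On the unit sphere, $x^2+y^2$ defines two conjugate conics meeting at the poles, and this is a regular pair. Removing one or both nodes gives the cases $g=0$ and $g=1$.
\proofend

\begin{cor}\label{cor:free}
The largest number of real points of a finite curve of class $\mcO(2k)$ is $\frac32k(k-1)+1$ on $\PP^2$, and $3k^2-2k+2$ on $Q$ if $k\ge2$.
\end{cor}

\proof
By (\ref{eq:upper}), this number is at most $p_a-g_0$. The curves with $s=0$ attain it.
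\proofend

\noindent{\sl Proof of Theorem~\ref{thm:asymp}.}
Since $p_a(2kL)=2k^2L^2+O(k)$, the upper bound follows from (\ref{eq:upper}). For the lower bound we degenerate $X$ by taking leading terms of sections along a flag, as in the work of Anderson \cite{anderson} and Kaveh \cite{kaveh}. We need only one large toric component of the limit.

Let $H$ be a very ample multiple of $L$, and put $e=H^2$. Choose a smooth real curve $D\in|H|$ through a real point $p$. Trivialize $H$ near $p$, and take real local coordinates $(x,y)$ such that $y$ is the equation of $D$. Fix an integer $c$ such that $ce\ge2g(D)$ and $H^0(X,lH)\to H^0(D,lH)$ is surjective for all $l\ge c$.

Let $a$ be a large integer, and put $m=a+c$ and $\Delta=\Delta(e,a,0)$. By the Riemann--Roch theorem on $D$, for each lattice point $(i,j)\in\Delta$ there is a real section of $mH$ of the form
\[
s_{ij}=y^j\bigl(x^i+O(x^{i+1})+O(y)\bigr).
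\]
These sections are linearly independent. Complete them to a real basis by sections $s'_1,s'_2,\dots$. Fix an integer $d>ea$. For $t\neq0$, embed $X$ in projective space by the sections $t^{-i-dj}s_{ij}$ and $ts'_1,ts'_2,\dots$. Let $\mcY\to\AAA^1$ be the closure of this family of images. It is flat.

As $t\to0$, the image of the point with coordinates $(tx,t^dy)$ tends to the point with homogeneous coordinates $(x^iy^j)_{(i,j)\in\Delta}$, followed by zeros. So $Y_0$ contains the toric surface $T$ of $\Delta$. We have $\deg T=ea^2$ and $\deg Y_0=em^2$. For large $a$ we have $2a^2>m^2$, so $T$ has multiplicity one in $Y_0$. Hence there is a dense open subset $T^0$ of the torus along which $Y_0$ coincides with $T$ and the family is smooth.

Let $l$ be large, and put $V=V(l\Delta)$ and $I=I(l\Delta)$. For $0\le s\le I$, Theorem~\ref{thm:trapezoid} gives an admissible $f$ for $l\Delta$ of type $(V+I-s,\,s)$. After a general positive rescaling of the variables, its set of nodes $Z$ lies in $T^0$. Let $\mcW$ be the space of real forms of degree $2l$. Toric surfaces are projectively normal, so $\mcW$ surjects onto the real polynomials supported in $2l\Delta$. Thus (R3) holds by Lemma~\ref{lem:indep}, and $f$ is the restriction of some $F\in\mcW$.

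Let $q_1,q_2,\dots$ be real forms of degree $l$ whose common zero set is $T$. Near $Z$ we have $Y_0=T$, and $F>0$ on $\RR T\setminus Z$. By compactness, $F+K\sum q_i^2$ is positive on $\RR Y_0\setminus Z$ for a large constant $K$. This is a regular pair on $Y_0$. By Lemma~\ref{lem:persist}, the surface $X$ carries a regular pair of type $(r,s)$ in the class $2lmH$ whenever
\begin{equation}\label{eq:range}
0\le s\le I,\qquad 0\le r\le V+I-s .
\end{equation}

Now keep $a$ fixed and let $k\to\infty$. Write $kL=lmH+N$, where $N$ is a very ample multiple of $L$ belonging to a fixed finite set. With $\beta=a^2/m^2$ we have
\[
V=\beta k^2L^2+O(k),\qquad I=\tfrac12\beta k^2L^2+O(k).
\]
The required number of nodes is $\nu=p_a(2kL)-g_k=(2-\gamma)k^2L^2+o(k^2)$. Since $\gamma>0$, we may assume that $2\beta>2-\gamma$, and then $0\le\nu\le V+2I$ for large $k$. Put
\[
s=\max\{0,\ \nu-V-I\},\qquad r=\nu-2s=\min\{\nu,\ 2(V+I)-\nu\}.
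\]
These numbers satisfy (\ref{eq:range}). By Lemma~\ref{lem:bertini}, there is a nodal finite curve of class $2kL$ with exactly $\nu$ nodes, of which $r$ are real. Its genus is $g_k$, and
\[
\frac r{k^2L^2}\longrightarrow\min\{2-\gamma,\ 3\beta-2+\gamma\}.
\]
Finally, $\beta\to1$ as $a\to\infty$.
\proofend

We finish with explicit cases of the construction in \S3, and with some values. As before, $\sigma=\frac12(y+y^{-1})$.

\begin{exmple}{\rm
Let $m=2$ and $s=0$. The function
\[
h=1-\tfrac2{81}(4\sin\theta-3\cos\theta+4)^2
\]
satisfies $|h|\le1$. It takes the value $1$ twice and the value $-1$ once. Formula (\ref{eq:split}) gives, up to a positive factor, the nonnegative polynomial
\[
f=(81\sigma-14x^2-48x-17)^2-256(1-x^2)(3x-4)^2 .
\]
It has five real zeros. The three tangencies give
\[
(x,y)=(0,1),\qquad(\tfrac{24}{25},1),\qquad(-\tfrac35,-1).
\]
The node of $\Gamma$ gives the two points with $x=\frac43$ and $\sigma=\frac{953}{729}$.}
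\end{exmple}

\begin{exmple}{\rm
Let $s=m-1$. Then all extrema of $h$ are $\pm1$, and we may take $h=\cos(m\theta-\phi)$ with $\phi>0$ small. This gives
\[
f=\sigma^2-2\cos\phi\,\sigma\,T_m(x)+T_m(x)^2-\sin^2\phi .
\]
The curve has $2m$ real nodes and $m-1$ imaginary pairs, and it splits into two conjugate rational curves.}
\end{exmple}

\begin{exmple}{\rm
For plane curves of degree $12$, Theorem~\ref{thm:exact} gives the following values. Those with $g\le3$ are in \cite{bdim}.
\[
\begin{array}{c|ccccccccccc}
g&0&1&2&3&4&5&6&7&8&9&9<g\le55\\ \hline
\delta_g(6)&37&38&39&40&41&42&43&44&45&46&55-g
\end{array}
\]}
\end{exmple}

\end{document}
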